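\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\vac}{\mathbf 1}
\newcommand{\SL}{\mathop{\mathrm {SL}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm {tr}}\nolimits}

\begin{document}

\title[The top weight of the $C_2$-algebra]
{The top weight of the $C_2$-algebra\\ of a holomorphic vertex operator algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zhu's $C_2$-algebra of a holomorphic vertex operator algebra has finite
dimension, but the category of modules gives no information on its size.
We prove that it vanishes in all weights greater than $c/4$, where $c$ is the
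central charge. This bound is attained for every $c$. The proof uses only
self-duality and the modularity of the trace functions, so these two properties
imply Zhu's finiteness condition. We also determine the $C_2$-algebra of the
moonshine module. Its top weight is $4$ and its dimension is $864299971$.
\end{abstract}

\maketitle

\section{Zhu's $C_2$-algebra, holomorphic vertex operator algebras
and the moonshine module}

In 1996, Y.~Zhu proved the modular invariance of the trace functions of a rational
vertex operator algebra $V$ under the assumption that the graded commutative algebra
$$
R(V)=V/C_2(V),\qquad C_2(V)=\langle\, a_{(-2)}b\mid a,b\in V\,\rangle,\qquad
[a]\cdot[b]=[a_{(-1)}b],
$$
has finite dimension (see \cite{Zh}). This {\it $C_2$-algebra} controls the generators
of $V$ (see \cite{GN}), and the nilpotency of the class $[\omega]$ of the conformal
vector is a source of modular differential equations. M.~Gaberdiel and T.~Gannon
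\cite{GG} raised the problem of understanding $R(V)$ beyond its finiteness. In many
examples it has the same dimension as Zhu's associative algebra $A(V)$, and so its size
is governed by the modules of $V$ (see \cite{GG}, \cite{FFL}). If $V$ is holomorphic,
then $A(V)=\CC$ and this comparison is of no use. One would like to know how far $R(V)$
can extend in this case, in terms of the central charge $c$.

The same question appeared in the study of Witten's extremal theories \cite{Wi}.
Gaberdiel \cite{Ga} conjectured that a monic modular differential equation of order $s$
for the character implies $[\omega]^s=0$. This would give a nilpotency order of size
$\sqrt c$. D.~Gaiotto \cite{Gai} observed that the conjecture fails for high tensor
powers of the moonshine module $V^\natural$ (see also \cite{GK}). To our knowledge no
explicit bound has replaced it, either for $[\omega]$ or for the whole algebra $R(V)$.
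For $V^\natural$ itself the relation $[\omega]^3=0$ was found in \cite{Ga}. Much is
known about the traces and the products of its vectors of small weight (see \cite{DM},
\cite{Ma}, \cite{Ho}, \cite{Tu}), but we know of no computation of $R(V^\natural)$.

In this paper we find the exact bound for the top weight of $R(V)$ and we compute
$R(V^\natural)$. To a linear form on $R(V)$ we attach a two-point function on the torus.
Its values at the half-periods have zeros of high order at both cusps of
$\Gamma_0(2)$, and the valence formula limits these orders.
\smallskip

All vertex operator algebras $V=\bigoplus_{n\ge 0}V_n$ below are defined over $\CC$.
We assume that $V_0=\CC\vac$, that $c>0$, and that $V$ has a non-degenerate invariant
bilinear form with $(\vac,\vac)=1$. Such a form is symmetric, and different weight
spaces are orthogonal. The invariance means that
\begin{equation}\label{eq-inv}
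(v_{(n)}a,\,b)=(-1)^h\sum_{i\ge 0}\frac1{i!}\,
\bigl(a,\,(L_1^iv)_{(2h-2-n-i)}b\bigr)\qquad (v\in V_h)
\end{equation}
(see \cite[\S 5]{FHL}). In particular $L_n$ is adjoint to $L_{-n}$. For $v\in V_h$ we
denote by $v\{m\}=v_{(h-1+m)}$ the mode which lowers weights by $m$, and we extend this
notation to all $v\in V$ by linearity.

Let $N_w$ be the orthogonal complement of $C_2(V)\cap V_w$ in $V_w$. It is the dual
space of the component $R(V)_w$ of weight $w$.

\begin{lemma}\label{lem-N}
Let $u\in N_w$.

{\rm (i)} We have $L_nu=0$ for $n=1$ and for $n\ge 3$, and $L_2u\in N_{w-2}$.

{\rm (ii)} If $v\in V_h$, then $v_{(n)}u=0$ for $n\ge 2h$. If moreover $h=w$, then
$v_{(2h-1)}u=(-1)^h(v,u)\vac$.

{\rm (iii)} The map $u\{s-r\}:V_s\to V_r$ is zero if $r+s<w$.
\end{lemma}
\begin{proof}
The space $C_2(V)$ contains all vectors $a_{(-n)}b$ with $n\ge 2$, and it is stable under
all operators $a_{(-1)}$ (see \cite[\S 4.4]{Zh}). Hence it contains
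$L_{-1}b=b_{(-2)}\vac$ and $L_{-n}b=\omega_{(1-n)}b$ for $n\ge 3$, and it is stable under
$L_{-2}$. This gives (i).

We apply (\ref{eq-inv}) with $a=u$. For $n\ge 2h$ all modes on the right have index at
most $-2$, so the right hand side is zero for every $b$. For $n=2h-1$ and $b=\vac$ only
the term with $i=0$ remains. This gives (ii).

For $a\in V_s$ we have $u\{s-r\}a=u_{(n)}a$ with $n=w+s-r-1$. If $r+s<w$, then $n\ge 2s$.
By skew-symmetry $u_{(n)}a$ is a linear combination of the vectors
$L_{-1}^i\,a_{(n+i)}u$ with $i\ge 0$. They vanish by (ii).
\end{proof}

We recall the definition of the trace functions. The fields
$Y[a,z]=Y(e^{zL_0}a,e^z-1)$ define a second vertex operator algebra structure on $V$,
with conformal vector $\omega-\frac c{24}\vac$. There is an isomorphism from the first
structure to the second one of the form $U=\exp\bigl(\sum_{n\ge 1}b_nL_n\bigr)$ with
$b_n\in\CC$ (see \cite[\S 4.2]{Zh} and \cite[\S 1]{Hu}). Since
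$U\omega=\omega+\frac c2b_2\vac$, we have $b_2=-\frac1{12}$. Lemma~\ref{lem-N}\,(i)
shows that
\begin{equation}\label{eq-U}
Uu=e^{-L_2/12}\,u\qquad\text{for } u\in N_w .
\end{equation}
We put
$$
Z(a)=\tr_V\bigl((Ua)\{0\}\,q^{L_0-c/24}\bigr),\qquad q=e^{2\pi i\tau}.
$$
Thus $Z(\vac)$ is the character of $V$. Let $E_k$ be the Eisenstein series with constant
term $1$, let $M_*=\bigoplus_k M_k=\CC[E_4,E_6]$ be the ring of modular forms for
$\SL_2(\ZZ)$, and let $\Delta=\eta^{24}$. We call $V$ {\it modular} if $c\in 8\ZZ$ and
\begin{equation}\label{eq-mod}
\eta^c\,Z(a)\in M_{k+c/2}\qquad\text{for all $k\ge 0$ and all $a\in V_k$}.
\end{equation}
Neither rationality nor the finiteness of $R(V)$ is a part of this definition.

The algebra $V$ is called {\it holomorphic} if it is rational, $\dim R(V)<\infty$, and
$V$ is its only irreducible module. (The invariant form exists automatically in this
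case.) For such $V$ and $a\in V_k$ the theorem of Zhu, in the form given in \cite{DLM},
says that $Z(a)$ is holomorphic on the upper half-plane and transforms with weight $k$
and with a character $\chi$ of $\SL_2(\ZZ)$ which does not depend on $a$. On the standard
generators we have $\chi(T)=e^{-2\pi ic/24}$ and $\chi(S)=1$, because $Z(\vac)$ is
positive at $\tau=i$. It follows that $c\in 8\ZZ$ and that $\chi$ is the character of
$\eta^{-c}$. Therefore every holomorphic algebra is modular.

\begin{theorem}\label{thm-main}
Let $V$ be a holomorphic or, more generally, a modular vertex operator algebra of
central charge $c$. Then
$$
R(V)_w=0\qquad\text{for all } w>\frac c4 .
$$
For every positive $c\in 8\ZZ$ there is a holomorphic $V$ with $[\omega]^{c/8}\ne 0$, and
hence with $R(V)_{c/4}\ne0$.
\end{theorem}

For $c=24$ this leaves the weights $w\le 6$. In the absence of vectors of weight one
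the last two of them disappear.

\begin{theorem}\label{thm-moon}
Let $V$ be a modular vertex operator algebra with $c=24$ and $V_1=0$, for example the
moonshine module $V^\natural$ of \cite{FLM}. Then
$$
C_2(V)=L_{-1}V+\bigoplus_{w\ge 5}V_w .
$$
The non-zero components of $R(V)$ have weights $0$, $2$, $3$, $4$ and dimensions
$$
1,\qquad 196884,\qquad 21296876,\qquad 842806210 .
$$
In particular $\dim R(V)=864299971$.
\end{theorem}

Both theorems are proved in \S 3. They rest on an estimate for the order of vanishing
of polynomials with modular coefficients, which is the subject of \S 2.

\section{Elliptic functions with modular coefficients}

In this section we work in the polynomial ring $M_*[X,Y]$, graded so that $X$ and $Y$
have weight $2$. The variable $Y$ stands for the Weierstrass function. The variable $X$
will keep track of the operator $L_2$ in (\ref{eq-U}). We put $t=q^{1/2}$.

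\begin{definition}
The order of a non-zero element
$$
P=\sum_{l,m,n\ge 0}p_{lmn}\;t^l\Bigl(X-\frac1{12}\Bigr)^m\Bigl(Y-\frac1{12}\Bigr)^n
\in\CC[[t]][X,Y]
$$
is the number $\nu(P)=\min\{\,l+2m+n\mid p_{lmn}\ne 0\,\}$. We put $\nu(0)=\infty$.
\end{definition}

We have $\nu(PQ)=\nu(P)+\nu(Q)$. We regard $M_*[X,Y]$ as a subring of $\CC[[t]][X,Y]$ by
means of $q$-expansions.
\smallskip

{\bf Example 1.} {\it The Weierstrass function.}
Let $x=e^{2\pi iz}$ and $y=q/x$. For $|x|<1$ and $|y|<1$ the Weierstrass function,
divided by $(2\pi i)^2$, is the power series
\begin{equation}\label{eq-wp}
\wp=\frac{E_2}{12}+\sum_{m\ge1}\frac{m\,(x^m+y^m)}{1-q^m}
=\frac1{12}+(x+y)+\dots\in\CC[[x,y]],\qquad q=xy .
\end{equation}
The polynomials $x+y$ and $xy$ are algebraically independent. Therefore, for
$P\in M_*[X,Y]$, {\it the order $\nu(P)$ is the lowest degree of a term of
$P(X,\wp)\in\CC[[x,y]][X]$}, where $x$ and $y$ have degree $1$ and $X-\frac1{12}$ has
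degree $2$.

With $\partial=x\partial_x-y\partial_y$ the differential equation of $\wp$ reads
$(\partial\wp)^2=4W(\wp)$, where
$$
W(Y)=Y^3-\frac{E_4}{48}\,Y+\frac{E_6}{864}.
$$
It follows by induction that $\partial^{2k-2}\wp=(2k-1)!\,p_k(\wp)$ for $k\ge 1$, where
$p_k\in M_*[Y]$ is monic of degree $k$ and homogeneous of weight $2k$. The three roots of
$W$ are the values of $\wp$ at the half-periods $x=-1$, $x=t$ and $x=-t$:
\begin{equation}\label{eq-e}
e_1=-\frac16-4q+O(q^2),\qquad
e_2=\frac1{12}+2t+O(t^2),\qquad e_3=\frac1{12}-2t+O(t^2).
\end{equation}

{\bf Example 2.} {\it Three polynomials of order two.}
The elements
$$
\Delta,\qquad K=12E_4X-E_6,\qquad W
$$
are irreducible in $M_*[X,Y]$, of weights $12$, $6$ and $6$. Each of them has order $2$,
since $\Delta=q+\dots$, while modulo $q$ we have $K\equiv 12(X-\frac1{12})$ and
$W\equiv(Y-\frac1{12})^2(Y+\frac16)$. All three give equality in the next proposition.

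\begin{proposition}\label{prop-order}
Let $P\in M_*[X,Y]$ be non-zero and homogeneous of weight $k$. Then
\begin{equation}\label{eq-order}
6\,\nu(P)\le k+6\deg_XP+2\deg_YP .
\end{equation}
If $P\in M_*[X]$ and equality holds, then $P$ is a constant multiple of $\Delta^aK^b$
for some $a,b\ge0$.
\end{proposition}
\begin{proof}
Both sides of (\ref{eq-order}) are additive on products, and the factors of a homogeneous
polynomial are homogeneous. So we may assume that $P$ is irreducible. By Example 2 we may
also assume that $P$ is not proportional to $K$ or to $W$. Let $d=\deg_XP$.

If $P\in M_*$, then (\ref{eq-order}) is the bound $\mathop{\rm ord}_qP\le k/12$ given by
the valence formula. Equality holds only if $P$ is proportional to a power of $\Delta$.

Let $P\in M_*[X]$ and $d\ge 1$. Then
$$
f=E_4^d\;P\Bigl(\frac{E_6}{12E_4}\Bigr)\in M_{k+4d}.
$$
By the Gauss lemma $f\ne 0$, because $K$ does not divide $P$. Our substitution replaces
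$X-\frac1{12}$ by a multiple of $q$. Hence $6\nu(P)\le 6\nu(f)\le k+4d<k+6d$. This proves
the proposition for all $P\in M_*[X]$, including the statement on equality.

Now let $P$ be any homogeneous polynomial of weight $k$ which is not divisible by $W$.
Its resultant with the irreducible monic polynomial $W$,
$$
Q=P(X,e_1)\,P(X,e_2)\,P(X,e_3),
$$
is a non-zero element of $M_*[X]$ of weight $3k$ and of degree at most $3d$. By
(\ref{eq-e}) the substitutions $Y=e_2$ and $Y=e_3$ do not decrease the order of any term
of $P$. The substitution $Y=e_1$ decreases it by at most $\deg_YP$. Thus
\begin{equation}\label{eq-Q}
\nu(Q)\ge 3\nu(P)-\deg_YP .
\end{equation}
We already know that $6\nu(Q)\le 3k+18d$. Together with (\ref{eq-Q}) this gives
(\ref{eq-order}).
\end{proof}

\begin{corollary}\label{cor-order}
Let $P\in M_*[X,Y]$ be homogeneous with $\deg_XP\le j$, $\deg_YP\le h$ and
$\nu(P)\ge h+2j$. Assume that the coefficient of $X^jY^h$ is a modular form of weight
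$\kappa$ with non-zero constant term. Let $F\in\CC[[q]]$ be the coefficient of $X^j$ in
$P(X,e_1)$. Then
$$
h+2j\le \frac\kappa2,
$$
and the constant term of $F$ is not zero. If $h+2j=\kappa/2$, then
\begin{equation}\label{eq-equal}
P(X,e_1)=F\cdot\Bigl(X-\frac{E_6}{12E_4}\Bigr)^j .
\end{equation}
\end{corollary}
\begin{proof}
The weight of $P$ is $\kappa+2h+2j$. So (\ref{eq-order}) gives
$6(h+2j)\le\kappa+4h+8j$, which is the required inequality.

The coefficient of $X^j$ in $P$ has degree at most $h$ in $Y$ and order at least $h$.
Modulo $q$ it is therefore equal to $C(Y-\frac1{12})^h$, and $C\ne0$ by assumption. Hence
the constant term of $F$ is $C(-\frac14)^h\ne 0$. In particular $W$ does not divide $P$.

Let $\kappa=2h+4j$. The resultant $Q$ has weight $12h+18j$ and degree at most $3j$, and
$\nu(Q)\ge 2h+6j$ by (\ref{eq-Q}). So (\ref{eq-order}) is an equality for $Q$, and $Q$ is
proportional to $\Delta^aK^b$. Its factor $P(X,e_1)$ can have no root other than the root
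of $K$. This gives (\ref{eq-equal}).
\end{proof}

\section{Two-point functions and the $C_2$-algebra}

In this section we attach a polynomial of the above type to each non-zero vector of
$N_w$. For $a,b\in V$ and $m\in\ZZ$ we put
$$
T_m(a,b)=\tr_V\bigl((Ua)\{m\}\,(Ub)\{-m\}\,q^{L_0-c/24}\bigr).
$$
We need Zhu's recursion formulae (see \cite[\S 4.3]{Zh}). In our notation they are
\begin{equation}\label{eq-Zhu}
\begin{aligned}
(1-q^m)\,T_m(a,b)&=\sum_{i\ge 1}\frac{m^i}{i!}\,Z(a_{(i)}b),\\
T_0(a,b)&=Z(a_{(-1)}b)+\sum_{k\ge1}\frac{B_{2k}}{(2k)!}\,E_{2k}\,Z(a_{(2k-1)}b),
\end{aligned}
\end{equation}
where $B_{2k}$ are the Bernoulli numbers. These are identities of formal series. They
follow from the Jacobi identity and the cyclicity of the trace, and they hold in every
vertex operator algebra.

The {\it two-point function} of $a$ and $b$ is the series
\begin{equation}\label{eq-G}
G(a,b)=\sum_{m\in\ZZ}T_m(a,b)\,x^m
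=q^{-c/24}\sum_{r,s\ge0}\tr_{V_s}\bigl((Ua)\{r-s\}\,(Ub)\{s-r\}\bigr)\,x^ry^s .
\end{equation}
We denote by $G^+(a,b)$ its symmetric part with respect to the exchange of $x$ and $y$.

\begin{theorem}\label{thm-P}
Let $V$ be modular and let $0\ne u\in N_w$. Let $j$ be the largest integer with
$L_2^ju\ne0$, and let $h=w-2j$. Then there is a homogeneous polynomial $P\in M_*[X,Y]$
with the following properties.

{\rm (a)} We have $\deg_XP\le j$ and $\deg_YP\le h$. The coefficient of $X^jY^h$ is
$\eta^cZ(\vac)\in M_{c/2}$.

{\rm (b)} We have $\nu(P)\ge w$.

{\rm (c)} If $V_1=0$, then $P(X,e_1)\equiv(1-cq)\,p(X) \bmod q^2$ for some $p\in\CC[X]$.
\end{theorem}
\begin{proof}
For $i\ge1$ we have
$$
\sum_{m\ne0}\frac{m^ix^m}{1-q^m}=\sum_{m\ge1}\frac{m^i\,(x^m-(-1)^iy^m)}{1-q^m}.
$$
This series is antisymmetric if $i$ is even. By (\ref{eq-wp}) it equals
$\wp-\frac1{12}E_2$ if $i=1$, and $(2k-1)!\,p_k(\wp)$ if $i=2k-1\ge3$. We substitute
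(\ref{eq-Zhu}) in (\ref{eq-G}). The terms with $E_2$ cancel, because $B_2=\frac16$. We
obtain $\eta^cG^+(a,b)=P_{a,b}(\wp)$, where
\begin{multline}\label{eq-Pab}
P_{a,b}(Y)=\eta^cZ(a_{(-1)}b)
+\sum_{k\ge2}\frac{B_{2k}}{(2k)!}\,E_{2k}\,\eta^cZ(a_{(2k-1)}b)\\
+\sum_{k\ge1}\eta^cZ(a_{(2k-1)}b)\,p_k(Y).
\end{multline}
The sums are finite. If $a\in V_m$ and $b\in V_n$, then (\ref{eq-mod}) shows that
$P_{a,b}$ is a homogeneous element of $M_*[Y]$ of weight $\frac c2+m+n$.

Let $u_i=L_2^iu/i!$ for $0\le i\le j$. By Lemma~\ref{lem-N}\,(i) we have
$u_i\in N_{w-2i}$. We choose $v\in V_h$ with $(v,u_j)=(-1)^h$ and define
$$
P(X,Y)=\sum_{i=0}^jX^i\,P_{v,u_i}(Y).
$$
This polynomial is homogeneous of weight $\frac c2+h+w$. By Lemma~\ref{lem-N}\,(ii) we
have $v_{(2k-1)}u_i=0$ for all $k>h$ and all $i$, and $v_{(2h-1)}u_j=\vac$. So (a) follows
from (\ref{eq-Pab}). (If $h=0$, only the first term of (\ref{eq-Pab}) occurs.)

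According to (\ref{eq-U})
$$
\sum_iX^i\,Uu_i=e^{(X-\frac1{12})L_2}\,u=\sum_i\Bigl(X-\frac1{12}\Bigr)^iu_i .
$$
Therefore (\ref{eq-G}) gives
\begin{equation}\label{eq-Pexp}
P(X,\wp)\prod_{n\ge1}(1-q^n)^{-c}
=\sum_{i=0}^j\Bigl(X-\frac1{12}\Bigr)^i
\sum_{r,s\ge0}\frac{g_i(r,s)+g_i(s,r)}2\;x^ry^s,
\end{equation}
where $g_i(r,s)$ is the trace of the composition of $u_i\{s-r\}:V_s\to V_r$ and
$(Uv)\{r-s\}:V_r\to V_s$. By Lemma~\ref{lem-N}\,(iii) we have $g_i(r,s)=0$ for
$r+s+2i<w$. The description of the order in Example 1 now gives (b).

Finally, we put $y=q/x$ and expand (\ref{eq-Pexp}) in powers of $q$. The coefficient of
$q^n$ on the right is a formal Laurent series in $x$ which collects the terms with $s=n$.
We have
$$
\wp=\frac1{12}+\frac x{(1-x)^2}+\sum_{n\ge1}q^n\sum_{m|n}m\,(x^m-2+x^{-m}).
$$
So the coefficient of $q^n$ on the left is the expansion at $x=0$ of a rational function
which is regular at $x=-1$. If $V_1=0$, then $g_i(r,1)=g_i(1,r)=0$ for all $r$, and the
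rational function for $n=1$ is zero. Putting $x=-1$ we obtain (c).
\end{proof}

\noindent
{\bf Remark.}
Let $V$ be the algebra of an even unimodular lattice $L$, and let $u=e^\alpha$, where
$\alpha$ is a shortest vector in its class modulo $2L$. Then $j=0$, and for $v$
proportional to $e^{-\alpha}$ the series $P(e_2)$ is the theta series of the coset
$L+\frac12\alpha$ multiplied by an eta quotient. In this case our estimate reduces to the
classical way of bounding the minimal norm of a coset by the valence formula.
\medskip

\noindent
{\bf 3.2. The top weight of $R(V)$.}
We deduce Theorem~\ref{thm-main}. If $R(V)_w\ne0$, then there is a non-zero $u\in N_w$.
The form $\eta^cZ(\vac)$ has constant term $1$. So the polynomial $P$ of
Theorem~\ref{thm-P} satisfies the conditions of Corollary~\ref{cor-order} with
$\kappa=c/2$, and
$$
w=h+2j\le \frac c4 .
$$

It remains to give the examples. The lattice algebra $V=V_{E_8}$ is holomorphic of
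central charge $8$. We have $C_2(V)\cap V_2=L_{-1}V_1$. The vector $\omega$ is orthogonal
to this space, and $(\omega,\omega)=4$. Hence $[\omega]\ne0$. On the other hand
$[\omega]^2=0$ by the bound just proved. The formula
$(a\otimes a')_{(-2)}=\sum_{m+n=-3}a_{(m)}\otimes a'_{(n)}$ shows that
$R(V\otimes V')=R(V)\otimes R(V')$ for any two algebras. It follows that in
$R(V_{E_8}^{\otimes m})$ the $m$-th power of the class of the conformal vector is
$m!\,[\omega]^{\otimes m}\ne0$. Here $c=8m$. This completes the proof of
Theorem~\ref{thm-main}.

\setcounter{theorem}{2}
\begin{corollary}\label{cor-gen}
Let $V$ be a modular vertex operator algebra of central charge $c$.

{\rm (a)} $V$ satisfies Zhu's finiteness condition, and
$\dim R(V)\le 1+\dim V_{c/4}$.

{\rm (b)} $V$ is strongly generated by its vectors of weight at most $c/4$.

{\rm (c)} We have $[\omega]^{c/8+1}=0$. If $[\omega]^{c/8}\ne0$, then the character of
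$V$ is $E_4^{c/8}/\eta^c$.
\end{corollary}
\begin{proof}
The operator $L_{-1}$ is injective on $V_n$ for $n\ge1$, and its image lies in $C_2(V)$.
So $\dim R(V)_w\le\dim V_w-\dim V_{w-1}$ for $w\ge2$. Summation over $w\le c/4$ gives (a).
Any graded complement of $C_2(V)$ strongly generates $V$ (see \cite{GN}). This gives (b).

The first claim of (c) is clear. Let $j=c/8$ and $[\omega]^j\ne0$. Then there is
$u\in N_{2j}$ with $(L_2^ju,\vac)=(u,L_{-2}^j\vac)\ne0$. For this $u$ we have $h=0$. The
polynomial $P\in M_*[X]$ has weight $6j$, degree $j$ and order at least $2j$. By
Proposition~\ref{prop-order} it is proportional to $K^j$. Its leading coefficient
$\eta^cZ(\vac)$ is therefore equal to $E_4^j$.
\end{proof}

Part (a) is a partial converse of Zhu's theorem; we do not claim that a modular algebra
is rational. We also note that our bound does not exclude the extremal theories of
\cite{Wi}. The argument of \cite{Ga} would need a relation $[\omega]^s=0$ in a weight not
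exceeding $c/24$.
\medskip

\noindent
{\bf 3.4. The $C_2$-algebra of the moonshine module.}
We prove Theorem~\ref{thm-moon}. Let $c=24$ and $V_1=0$. We first show that $N_5=N_6=0$.
Suppose that $0\ne u\in N_w$ with $w=5$ or $6$, and take $j$, $h$ and $P$ as in
Theorem~\ref{thm-P}. The weight of $P$ is $12+2h+2j$. By Theorem~\ref{thm-P}\,(c) and
Corollary~\ref{cor-order}
\begin{equation}\label{eq-gap}
P(X,e_1)\equiv(1-24q)\,p(X)\bmod q^2,\qquad p\ne 0,\quad \deg p=j .
\end{equation}

We shall use the ring $M_*[Y]/(W)$, which is the ring of modular forms for $\Gamma_0(2)$.
Since $W$ is linear in $E_6$, this ring is freely generated by
$$
A=-6Y\qquad\text{and}\qquad\Theta=48Y^2-\frac13E_4
$$
of weights $2$ and $4$. We denote by $f^{(1)}$ and $f^{(2)}$ the values of
$f\in\CC[A,\Theta]$ at $Y=e_1$ and at $Y=e_2$. They are the expansions of $f$ at the two
cusps. From (\ref{eq-e}) we get
\begin{equation}\label{eq-cusps}
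\begin{aligned}
A^{(1)}&=1+24q+O(q^2),&\qquad \Theta^{(1)}&=1-16q+O(q^2),\\
A^{(2)}&=-\tfrac12-12t+O(t^2),&\qquad \Theta^{(2)}&=16t+O(t^2).
\end{aligned}
\end{equation}
In particular a homogeneous $f$ with $f^{(2)}=O(t^h)$ is divisible by $\Theta^h$. Let
$\overline P\in\CC[A,\Theta][X]$ be the class of $P$. The polynomial $P(X,e_2)$ has order
at least $h+2j$ and degree at most $j$, so all its coefficients are $O(t^h)$. Hence
$\overline P$ is divisible by $\Theta^h$. There are three cases.
\smallskip

{\it Case 1: $j=0$.} Then $h=w$, and $\overline P$ has weight $24$ or $22$. It is a
constant multiple of $\Theta^6$ or of $A\Theta^5$. At $Y=e_1$ these two forms begin with
$1-96q$ and $1-56q$. This contradicts (\ref{eq-gap}).
\smallskip

{\it Case 2: $j\ge1$ and $w=6$.} Here (\ref{eq-equal}) applies. The quotient of the
coefficients of $X^{j-1}$ and $X^j$ in $P(X,e_1)$ is
$$
-\frac{jE_6}{12E_4}=-\frac j{12}\,(1-744q+\dots).
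$$
But by (\ref{eq-gap}) this quotient is constant modulo $q^2$.
\smallskip

{\it Case 3: $j\ge1$ and $w=5$.} Since $V_1=0$, we have $j=1$ and $h=3$. We write
$$
\overline P=\Theta^3\Bigl(fX-\frac g{12}\Bigr)
=\Theta^3\Bigl(f\cdot\Bigl(X-\frac1{12}\Bigr)+\frac{f-g}{12}\Bigr),
$$
where $f$ and $g$ have weights $6$ and $8$. We have $\nu(P(X,e_2))\ge5$ and
$\nu(P(X,e_1))\ge5-3=2$. The second inequality says that $f^{(1)}-g^{(1)}$ is divisible by
$q$. By (\ref{eq-gap}) with $X=\frac1{12}$ it is then divisible by $q^2$. Thus
\begin{equation}\label{eq-fg}
f^{(2)}\equiv g^{(2)}\bmod t^2,\qquad f^{(1)}\equiv g^{(1)}\bmod q^2 .
\end{equation}
Moreover (\ref{eq-gap}) shows that $f^{(1)}$ is a non-zero multiple of $1+24q$ modulo
$q^2$. After rescaling $P$ this forces $f=A^3+3A\Theta$, and
$$
f^{(1)}=4+96q+\dots,\qquad f^{(2)}=-\frac18-33t+\dots\,.
$$
For $g=\gamma_0A^4+\gamma_1A^2\Theta+\gamma_2\Theta^2$ the expansions (\ref{eq-cusps})
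give
\begin{align*}
g^{(2)}&=\frac{\gamma_0}{16}+(6\gamma_0+4\gamma_1)\,t+\dots,\\
g^{(1)}&=(\gamma_0+\gamma_1+\gamma_2)+(96\gamma_0+32\gamma_1-32\gamma_2)\,q+\dots\,.
\end{align*}
The first congruence in (\ref{eq-fg}) gives $\gamma_0=-2$ and $\gamma_1=-\frac{21}4$. The
constant term of the second one gives $\gamma_2=\frac{45}4$. Then
$g^{(1)}=4-720q+\dots$, which contradicts (\ref{eq-fg}).
\smallskip

So $N_5=N_6=0$. Together with Theorem~\ref{thm-main} this shows that $V_w\subset C_2(V)$
for all $w\ge5$.

Now let $a$ and $b$ be homogeneous, and let $a_{(-2)}b$ be a non-zero vector of weight
$w\le4$. Then $a\notin V_0$, so the weight of $a$ is at least $2$ and the weight of $b$
is at most $1$. Hence $b\in\CC\vac$, and $C_2(V)\cap V_w=L_{-1}V_{w-1}$. This proves the
formula for $C_2(V)$. The conditions $\Delta Z(\vac)\in M_{12}$ and $V_1=0$ determine the
character:
$$
Z(\vac)=q^{-1}+196884\,q+21493760\,q^2+864299970\,q^3+\dots\,.
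$$
The dimensions of $R(V)_w$ for $w=2,3,4$ are the differences $\dim V_w-\dim V_{w-1}$.
This completes the proof of Theorem~\ref{thm-moon}.
\smallskip

For $V=V^\natural$ the known decompositions of the first weight spaces (see \cite{FLM})
give the action of the Monster on the $C_2$-algebra. Denoting the irreducible
representations by their dimensions, we obtain
\begin{gather*}
R(V^\natural)_2=\mathbf{1}\oplus\mathbf{196883},\qquad
R(V^\natural)_3=\mathbf{21296876},\\
R(V^\natural)_4=\mathbf{1}\oplus\mathbf{196883}\oplus\mathbf{842609326}.
\end{gather*}

\end{document}
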